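# The Critical Length Scale for Generalized Seiberg–Witten Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article proves sharp estimates, valid across the singular set, for solutions of the two-spinor Seiberg–Witten, flat $\mathrm{SL}(2,\mathbb C)$, complex anti-self-dual and Vafa–Witten equations whose spinor has large $L^2$-norm $\varepsilon^{-1}$. If $\Phi$ is the renormalized spinor, the curvature (its self-dual part in dimension 4) is at most $C\varepsilon^{-4/3}\exp(-c|\Phi|^3/\varepsilon)$, and $|\Phi|^2$ is uniformly Lipschitz above the scale $\varepsilon^{2/3}$. Nothing is assumed about the limiting $\mathbb Z_2$-harmonic spinor or its singular set.

In dimension 3, and for flat connections in every dimension, the limits at the scale $\varepsilon^{2/3}$ are then classified. The only non-trivial one is the fiducial solution of Hitchin's equations, and its size is determined by the leading coefficient of the $\mathbb Z_2$-harmonic spinor.

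**Contents.** 1. Introduction. 2. Rank-One Dirac Systems. 3. Persistence of Cones. 4. Concentration Estimates. 5. Generalized Seiberg–Witten Equations. 6. Limiting Profiles. Appendix A. The Frequency Function. Appendix B. Harmonic Sections of the Möbius Bundle.

## 1. Introduction

Let $(Y,g)$ be a closed, oriented manifold of dimension 3 or 4. A system of **generalized Seiberg–Witten equations** on $Y$ couples a spinor $\Psi$ to a connection $A$. In terms of $\varepsilon=\|\Psi\|_{L^2}^{-1}$ and $\Phi=\varepsilon\Psi$, it reads
$$D_A\Phi=0,\qquad \varepsilon^2\star F_A+\tfrac12\mu(\Phi,\Phi)=0,\qquad \|\Phi\|_{L^2}=1, \tag{1.1}$$
with $F_A^+$ in place of $\star F_A$ in dimension 4. The moduli spaces can fail to be compact because $\varepsilon$ can tend to zero. Taubes [T1, T2, T4, T5], Haydys–Walpuski [HW] and Walpuski–Zhang [WZ] showed that in the basic examples $\Phi$ then subconverges to a **$\mathbb Z_2$-harmonic spinor** $\Phi_0$. The convergence is weak away from the **singular set** $\mathcal Z=|\Phi_0|^{-1}(0)$. Across $\mathcal Z$, these theorems give at best a Hölder bound on $|\Phi|$ with an unspecified exponent.

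Parker [P1] used concentrating Dirac operators to prove exponential decay and smooth convergence on compact subsets of $Y-\mathcal Z$, under an extra hypothesis in the non-abelian four-dimensional case. The behavior at $\mathcal Z$, where the curvature accumulates, has been understood for special families. These include solutions of Hitchin's equations [MSWW, Mo] and the solutions glued from a non-degenerate $\mathbb Z_2$-harmonic spinor with smooth singular set [P2, P3]. In the glued solutions the curvature fills a tube of radius $\varepsilon^{2/3}$ and is modeled on the fiducial solution of Hitchin's equations.

Appendix A of [P1] suggests that $\varepsilon^{2/3}$ is the characteristic length for the convergence, and obtains decay at this scale assuming non-degeneracy and a priori bounds on the solutions. It also proposes extracting and identifying limiting profiles at this scale, as a route to the surjectivity of gluing. For an arbitrary sequence the difficulty is that $\mathcal Z$ need not be a submanifold [TW, CH], so there is no model solution to perturb.

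This article proves that $\varepsilon^{2/3}$ is the critical length for all solutions, and identifies the profiles. It has three parts. Sections 2–4 establish the estimates for an abstract class of Dirac systems. Section 5 shows that the gauge-theoretic equations belong to this class. Section 6 classifies the limiting profiles.

### 1.1. Main Results

Six cases are considered. The first four are those of [P1].

**Case (I):** the two-spinor Seiberg–Witten equations on a closed 3-manifold.

**Case (II):** the flat $\mathrm{SL}(2,\mathbb C)$ equations on a closed 3-manifold.

**Case (III):** the two-spinor Seiberg–Witten equations on a closed 4-manifold.

**Case (IV):** the $\mathrm{SL}(2,\mathbb C)$ anti-self-dual equations on a closed 4-manifold.

**Case (V):** the $SU(2)$ or $SO(3)$ Vafa–Witten equations on a closed 4-manifold.

**Case (VI):** equivariant harmonic maps $u:\widetilde Y\to\mathbb H^k$, for $Y$ closed of any dimension $n\ge3$. Here $\Psi=du$, and $A$ is the pulled-back connection. For $k=3$ this includes flat $\mathrm{SL}(2,\mathbb C)$ connections with harmonic metrics.

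Write $\mathsf F_A$ for $F_A^+$ in Cases (III)–(V), and for $F_A$ in the others.

**Theorem 1.1.** *In each of Cases (I)–(VI) there are constants $C,c>0$, depending only on the background data, such that every solution with $\varepsilon\le1$ satisfies*
$$|\mathsf F_A|\le \frac{C}{\varepsilon^{4/3}}\exp\Big(-\frac{c|\Phi|^3}{\varepsilon}\Big), \tag{1.2}$$
$$\big||\Phi|^2(x)-|\Phi|^2(y)\big|\le C\big(\operatorname{dist}(x,y)+\varepsilon^{2/3}\big) \tag{1.3}$$
*everywhere on $Y$. In Cases (I), (II) and (VI), moreover,*
$$|\nabla_A\Phi|\le \frac{C}{|\Phi|+\varepsilon^{1/3}}, \tag{1.4}$$
*so $|\Phi|$ is uniformly bounded in $C^{0,1/2}(Y)$.*

Where $|\Phi|$ is comparable to $\operatorname{dist}(\cdot,\mathcal Z)^{1/2}$, the exponent in (1.2) is the one in [P1, Appendix A]. The integral bounds are also those of a tube of radius $\varepsilon^{2/3}$ about a submanifold of codimension 2.

**Theorem 1.2.** *In each of Cases (I)–(VI), for $1<p\le\infty$ and $\varepsilon\le1$,*
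$$\|\mathsf F_A\|_{L^p(Y)}\le C_p\,\varepsilon^{-\frac43(1-\frac1p)} .$$
*In particular, on a fixed bundle the full Yang–Mills energy is at most $C\|\Psi\|_{L^2}^{4/3}$.*

To describe the profiles, split $\mathbb R^n=\mathbb C\times\mathbb R^{n-2}$ isometrically, with coordinates $(w,z)$. A **cone of amplitude $b>0$** is a two-valued solution of the flat Dirac equation of the form
$$\nu_{\mathcal C}=\sqrt b\,\big(\operatorname{Re}(w^{1/2})\,a_1+\operatorname{Im}(w^{1/2})\,a_2\big),\qquad a_1,a_2\text{ orthonormal}. \tag{1.5}$$
In Cases (I), (II) and (VI), each cone is the asymptotic limit of a **fiducial solution** on $\mathbb R^n$ with $\varepsilon=1$. This is the pull-back of the solution of Hitchin's equations on $\mathbb C$ recalled in Section 6.1. Its curvature has maximum $c_*b^{2/3}$, for a constant $c_*$ depending only on the case.

**Theorem 1.3.** *In Cases (I), (II) and (VI), let $(\Psi,A)$ be a solution on $\mathbb R^n$ with $|\Psi|^2\le C(1+|y|)$. Then either $A$ is flat and $\Psi$ is parallel, or $(\Psi,A)$ is a translate of a fiducial solution.*

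**Theorem 1.4.** *In Cases (I), (II) and (VI), let $(\Phi_i,A_i,\varepsilon_i)$ be solutions with $\varepsilon_i\to0$ that converge to a $\mathbb Z_2$-harmonic spinor $\Phi_0$.*

1. *At each $x\in\mathcal Z$ one has $\Phi_0(\exp_xy)=\pm\nu_x(y)+o(|y|^{1/2})$, where $\nu_x$ is either zero or a cone. Let $b(x)\geq0$ be its amplitude.*
2. *Suppose $x_i\to x$ and $|\Phi_i(x_i)|=O(\varepsilon_i^{1/3})$. Then the rescalings $\varepsilon_i^{-1/3}\Phi_i(\exp_{x_i}(\varepsilon_i^{2/3}y))$ and their connections subconverge in $C^\infty_{loc}(\mathbb R^n)$ modulo gauge. The limit is a translate of a fiducial solution of $\nu_x$ if $b(x)>0$, and is flat and parallel if $b(x)=0$.*
3. *Such points $x_i$ exist whenever $b(x)>0$, and*
$$\lim_{i\to\infty}\varepsilon_i^{4/3}\|F_{A_i}\|_{C^0(Y)}=c_*\sup_{\mathcal Z}b^{2/3},$$
*where the supremum is $0$ if $\mathcal Z$ is empty.*

**Remark 1.5.** By Theorem 1.4, the exponents in (1.2) and (1.4) are attained whenever $b\not\equiv0$. The solutions of [MSWW], pulled back to the product of a surface and a torus, also show that Theorem 1.2 is sharp for every $p$. The proofs use the background only through finitely many derivative bounds. The results therefore hold when the background varies in a smoothly convergent sequence, as it does in [P3].

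**Remark 1.6.** In Cases (IV) and (V), Theorems 1.1 and 1.2 allow bubbling and need no convergence of the connections. In Cases (III)–(V), no pointwise bound on $F_A^-$ and no classification of profiles is claimed. Gauge groups of higher rank, and the equations with more than two spinors, are not treated. The surjectivity of gluing also requires a global uniqueness argument, which is not given here.

**Remark 1.7.** For the limit $\Phi_0$ alone, the exponent $1/2$ and the uniqueness of cones belong to the theory of two-valued harmonic functions and spinors; see [SW, KW, T3] and especially Li–Parise–Zhang [LPZ]. The issue here is uniformity in $\varepsilon$ at the endpoint exponent.

The starting point is the fact that each component of the spinor has subharmonic norm, which Taubes exploited in [T6]. It is used here to prove a tilt-excess decay in the manner of Allard [Al], where the tilt is that of a 2-plane in the space of spinors. Together with the Dirac equation, this makes a quadratic differential approximately harmonic, with errors that are summable over scales. Theorems 1.1 and 1.3 are analogous to theorems of Soave–Zilio [SZ] and Wang [W] on phase separation, where the interface has codimension 1.

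## 2. Rank-One Dirac Systems

Let $Y$ be a closed, connected Riemannian manifold of dimension $n\ge3$, or $\mathbb R^n$. The **background data** are Euclidean bundles $E,E'$ with metric connections, an endomorphism $\mathcal R$ of $E$, and a parallel map $\gamma:T^*Y\otimes E\to E'$ satisfying
$$|\gamma(\xi)a|=|\xi||a|.$$
On $\mathbb R^n$ the data are constant and $\mathcal R=0$. Throughout, $\Delta=-\nabla^*\nabla$, which is opposite to the convention of [P1].

Let $V$ be another Euclidean bundle. For $\Phi\in E\otimes V$ and $a\in E$, let $\Phi_a\in V$ be the contraction. With sums over an orthonormal basis of $E$, set
$$Q_{ab}=\langle\Phi_a,\Phi_b\rangle,\qquad \omega=\sum_{a<b}(a\wedge b)\otimes(\Phi_a\wedge\Phi_b),\qquad \mathcal N(\Phi)_a=\sum_c\big(|\Phi_c|^2\Phi_a-\langle\Phi_a,\Phi_c\rangle\Phi_c\big).$$
Then $\operatorname{tr}Q=|\Phi|^2$ and $\mathcal N=\frac12\operatorname{grad}|\omega|^2$. The tensor $\omega$ vanishes exactly when $\Phi$ has rank at most one.

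**Definition 2.1.** A solution of the **rank-one Dirac system** with parameter $\varepsilon>0$ is a metric connection $A$ on $V$ and a smooth section $\Phi$ of $E\otimes V$ with
$$\gamma(\nabla_A\Phi)=0,\qquad \Delta_A\Phi=\varepsilon^{-2}\mathcal N(\Phi)+\mathcal R\Phi. \tag{2.1}$$

No bound on $F_A$ is assumed. Constants in Sections 2–4 are independent of $V$, $A$, $\Phi$ and $\varepsilon$.

The **rescaling** of $\Phi$ about $x$ with radius $r$ and height $m$ is $m^{-1}\Phi(\exp_x(ry))$. It solves (2.1) for the dilated background, with parameter $\varepsilon/(rm)$. We trivialize $TY,E,E'$ by radial parallel transport, so that $\gamma$ is a fixed constant map. The rescaling is called a **$\delta$-solution** for any $\delta\ge r^2$, and for any $\delta\ge0$ if $Y=\mathbb R^n$. On a fixed ball its background is flat up to $O(\delta)$ in $C^2$, and $\delta$ is always taken small.

A $\delta$-solution can be rescaled again about any point. The resulting change of coordinates and trivialization is a translation and a dilation, up to $O(\delta)$ in $C^1$.

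### 2.1. Differential Inequalities

Let $\Phi$ be a $\delta$-solution on $B_1$, and put $X=\nabla_A\Phi$. Define the non-negative symmetric form
$$\mathcal E_{ab}=\langle X_a,X_b\rangle+\varepsilon^{-2}\sum_c\langle\Phi_a\wedge\Phi_c,\Phi_b\wedge\Phi_c\rangle,\qquad e=\operatorname{tr}\mathcal E .$$
The sum over $c$ equals $\langle\mathcal N(\Phi)_a,\Phi_b\rangle$ and is symmetric in $a,b$. For constant vectors $a,b$, equation (2.1) therefore gives
$$\tfrac12\Delta Q_{ab}=\mathcal E_{ab}+O(\delta)|\Phi|(|\Phi|+|X|),\qquad \tfrac12\Delta|\Phi|^2=e+O(\delta)|\Phi|^2, \tag{2.2}$$
$$\operatorname{div}\big(\langle\nabla\Phi_a,\Phi_b\rangle-\langle\Phi_a,\nabla\Phi_b\rangle\big)=O(\delta)|\Phi|(|\Phi|+|X|). \tag{2.3}$$

For a constant subspace $\Pi\subset E$, let $P$ and $P^\perp$ be the orthogonal projections to $\Pi$ and $\Pi^\perp$. Set
$$e_\Pi=\operatorname{tr}(P^\perp\mathcal E),\qquad u_\Pi=|P^\perp\Phi|^2+\delta|\Phi|^2 .$$
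In (2.2) the error $C\delta|\Phi||X|$ is at most $\delta e+C\delta|\Phi|^2$, so
$$\Delta u_\Pi\ge e_\Pi-Cu_\Pi . \tag{2.4}$$
The mean value inequality, and integration against a cut-off function, give for $s<1$
$$\sup_{B_s}u_\Pi+\int_{B_s}e_\Pi\le C_s\int_{B_1}u_\Pi . \tag{2.5}$$
The choice $\Pi=0$ is allowed. The Dirac equation enters through the next lemma.

**Lemma 2.2.** *If $\dim\Pi=1$, then $e\le Ce_\Pi$. If $\dim\Pi=2$, then the trace-free part of $\mathcal E|_\Pi$ is bounded by $C\sqrt{e\,e_\Pi}$.*

*Proof.* The Dirac equation is $\sum_a\gamma(X_a)a=0$, and $|\gamma(X_a)a|=|X_a|$. If the unit vector $a$ spans $\Pi$, then $|X_a|\le C|P^\perp X|$. Every non-zero term $\Phi_b\wedge\Phi_c$ has an index in $\Pi^\perp$. This proves the first statement.

If $a,b$ is any orthonormal basis of $\Pi$, then in the same way $\big||X_a|-|X_b|\big|\le C|P^\perp X|$. The term $|\Phi_a\wedge\Phi_b|^2$ cancels in $\mathcal E_{aa}-\mathcal E_{bb}$, and the other wedge terms contribute at most $e_\Pi$. Now choose $a,b$ to diagonalize $\mathcal E|_\Pi$. ∎

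**Lemma 2.3.** *Suppose $|\Phi|\le\Lambda$ on $B_1$. For $a\in E$, let $\lambda=\delta+\int_{B_1}|Q-a\otimes a|$. If $\lambda\le1$, then*
$$\sup_{B_{1/2}}|Q-a\otimes a|\le C_\Lambda\sqrt\lambda .$$

*Proof.* Let $\Pi$ be a line containing $a$. By (2.5), $u_\Pi\le C\lambda$ on $B_{3/4}$. By Lemma 2.2 and (2.4), $0\le e\le C(\Delta u_\Pi+\lambda)$ there. So for a suitable $C'$, both
$$|\Phi|^2-|a|^2\qquad\text{and}\qquad |a|^2-|\Phi|^2+C'u_\Pi$$
have Laplacian at least $-C\lambda$ and $L^1$-norm at most $C\lambda$ on $B_{3/4}$. Hence $\big||\Phi|^2-|a|^2\big|\le C\lambda$ on $B_{1/2}$. Combined with $|P^\perp\Phi|^2\le C\lambda$, this gives the claim. ∎

Suppose the largest singular value $s_1$ of $\Phi$ is simple, with local unit singular vector $\sigma\in\Gamma(V)$. Write
$$\Phi=\nu\otimes\sigma+\Phi',\qquad \nu=\langle\Phi,\sigma\rangle,\qquad |\nu|=s_1,\qquad|\Phi'|\le|\omega|/s_1 .$$
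Let $X'$ be the component of $X$ in $E\otimes\sigma^\perp$. Where $|\Phi'|\le s_1/2$, differentiating $\Phi\Phi^*\sigma=s_1^2\sigma$ and the definition of $\nu$ gives
$$|\nabla\sigma|\le \frac{C(s_1|X'|+|\Phi'||X|)}{s_1^{2}},\qquad \nabla\nu=\langle X,\sigma\rangle+\langle\Phi',\nabla\sigma\rangle,\qquad |\gamma(\nabla\nu)|\le C|\Phi'||\nabla\sigma|. \tag{2.6}$$

### 2.2. Limits

A sequence of $\delta_i$-solutions is **degenerating** on $\Omega\subset\mathbb R^n$ if $\varepsilon_i\to0$, $\delta_i\to0$, and $|\Phi_i|$ is locally uniformly bounded.

**Proposition 2.4.** *Along a subsequence of a degenerating sequence, $Q_i\to\nu\otimes\nu$ locally uniformly, where $\pm\nu$ is a continuous two-valued map to $E$. Where $\nu\ne0$, its branches are harmonic and satisfy $\gamma(\nabla\nu)=0$. Extended by zero, $|\nabla\nu|$ lies in $L^2_{loc}(\Omega)$.*

*Proof.* By (2.5), $e_i$ is bounded in $L^1_{loc}$. Thus $\omega_i\to0$ in $L^2_{loc}$, and a subsequence of $Q_i$ converges in $L^2_{loc}$ and weakly in $L^{1,2}_{loc}$. The limit $Q$ is non-negative and has rank at most one almost everywhere. By (2.2), $\Delta\operatorname{tr}Q\ge c|\nabla Q|^2$ locally as distributions.

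Fix $x$. The spherical means of $\operatorname{tr}Q$ about $x$ are bounded, so
$$\int_0^{r_0} r^{1-n}\Big(\int_{B_r(x)}|\nabla Q|^2\Big)dr<\infty .$$
Hence $r^{2-n}\int_{B_r(x)}|\nabla Q|^2$ is arbitrarily small for suitable small $r$. By the Poincaré inequality, $Q$ is then close in mean on $B_r(x)$ to a constant $a\otimes a$. So is $Q_i$ for large $i$, and Lemma 2.3 shows that $Q_i$ has small oscillation near $x$. It follows that $Q_i$ converges locally uniformly to a continuous limit $\nu\otimes\nu$.

On a small ball where $\nu\ne0$, we have $\Phi_i'\to0$ and, after choosing signs, $\nu_i\to\nu$ uniformly. By (2.6), $\nabla\nu_i-\langle X_i,\sigma_i\rangle$ and $\gamma(\nabla\nu_i)$ tend to zero in $L^2$. This gives the Dirac equation, and the $L^2$ bound follows by lower semicontinuity. Finally, $\gamma_j^*\gamma_k+\gamma_k^*\gamma_j=2\delta_{jk}$ implies $\Delta\nu=0$. ∎

Call such a $\nu$ a **limit section**. By a diagonal argument, a locally bounded sequence of limit sections subconverges locally uniformly to a limit section. For $\nu\not\equiv0$ on a connected domain, set
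$$h(x,r)=\operatorname{avg}_{\partial B_r(x)}|\nu|^2,\qquad N(x,r)=\frac{r\,\partial_rh}{2h}.$$
The following facts are familiar from [T3, SW, LPZ]. Appendix A proves them in the present setting.

**Proposition 2.5.** *Let $\nu\not\equiv0$ be a limit section.*

1. *$h>0$, and $N$ is non-negative and non-decreasing in $r$. If $N(x,\cdot)$ is constant on $(0,R)$, then $\nu$ is homogeneous about $x$ on $B_R(x)$. The function $N(x,0^+)$ is upper semicontinuous.*
2. *If $\nu(x)=0$, then $N(x,r)\ge\frac12$. Equality holds only if $\nu$ is a cone centered at $x$ on $B_r(x)$.*
3. *The zero set of $\nu$ has Hausdorff dimension at most $n-2$.*

In particular, a bounded limit section on $\mathbb R^n$ is constant. A limit section on $\mathbb R^n$ with $\nu(0)=0$ and $|\nu|^2\le C(1+|y|)$ is zero or a cone.

## 3. Persistence of Cones

A **unit cone** $\mathcal C$ is a cone of amplitude 1. The unit cones form a compact set. Write $Q_{\mathcal C}=\nu_{\mathcal C}\otimes\nu_{\mathcal C}$ and $\Pi_{\mathcal C}=\operatorname{span}(a_1,a_2)$. This section shows that a solution which is close to a cone at one scale stays close to the same cone down to the critical scale.

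**Theorem 3.1.** *There is $\beta>0$ with the following property. For every $\tau>0$ there is $\eta>0$ such that, if $\Phi$ is an $\eta$-solution on $B_1$ and $\sup_{B_1}|Q-Q_{\mathcal C}|\le\eta$ for a unit cone $\mathcal C$, then*
$$\sup_{B_r}|Q-Q_{\mathcal C}|\le\tau r\qquad\text{for }\ \frac\rho\eta\le r\le1,\qquad\text{where }\ \rho=|\Phi(0)|^2+\varepsilon^{2/3}. \tag{3.1}$$
*Moreover, there is a 2-plane $\Pi$ with $\sup_{B_r}|P^\perp\Phi|^2\le r^{1+2\beta}$ for the same $r$.*

The proof rests on the following decay lemma. For a 2-plane $\Pi$, define the **tilt** $t$ by
$$t^2=\sup_{B_1}|P^\perp\Phi|^2+\delta .$$

**Lemma 3.2.** *There are $\theta\in(0,\frac18]$, $\tau_0>0$ and $C$ with the following property. If $\varepsilon$, $t$ and $\sup_{B_1}|Q-Q_{\mathcal C}|$ are all at most $\tau_0$, then there is a 2-plane $\hat\Pi$ with*
$$|\hat P-P|\le Ct,\qquad \theta^{-1}\sup_{B_\theta}|\hat P^\perp\Phi|^2+\theta^2\delta\le\tfrac14t^2 .$$

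*Proof.* The constants $\theta$ and $C$ are fixed below. Suppose there are counterexamples with $\tau_0\to0$; necessarily $t_i>0$. After passing to a subsequence the cones converge to some $\mathcal C$, the sequence degenerates to $\nu=\nu_{\mathcal C}$, and $\Pi_i\to\Pi_{\mathcal C}$. Put $W_i=t_i^{-1}P_i^\perp\Phi_i$. Then $|W_i|\le1$, and (2.5) bounds $t_i^{-2}e_{\Pi_i}$ in $L^1_{loc}$. In particular $\nabla W_i$ is bounded in $L^2_{loc}$.

*Step 1: the blow-up is harmonic.* On a small ball away from the axis $\{w=0\}$, write $W_i=f_i\otimes\sigma_i+W_i'$ with $W_i'\in E\otimes\sigma_i^\perp$. The wedge terms in $e_{\Pi_i}$ show that
$$|\nu_i|^2|W_i'|^2\le\varepsilon_i^2t_i^{-2}e_{\Pi_i},$$
so $W_i'\to0$ in $L^2$. By (2.6), $f_i$ is bounded in $L^{1,2}$. A subsequence converges, weakly in $L^{1,2}$ and strongly in $L^2$, to a $\Pi_{\mathcal C}^\perp$-valued map $f$.

Choose $b\in E$ with $\nu_b\ne0$ on the ball. Apply (2.3) with $a$ ranging over $\Pi_i^\perp$, and divide by $t_i$. The right side tends to zero in $L^2$, because $\delta_i/t_i\le t_i$. The vector field on the left is
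$$(\nu_i)_b\nabla f_i-f_i\nabla(\nu_i)_b+O\big((|W_i'|+|\Phi_i'|)(1+|X_i|+|\nabla W_i|)\big),$$
and the error tends to zero in $L^1$. Hence $\operatorname{div}(\nu_b\nabla f-f\nabla\nu_b)=0$. Since $\nu_b$ is harmonic and non-zero, $\Delta f=0$.

*Step 2: rotating the plane.* The maps $f$ and $\nu$ change sign together. So, after a diagonal argument, $f$ is a harmonic section of the Möbius bundle over $B_1-\{w=0\}$ with $|f|\le1$. By Lemma B.1 there is a linear map $T:\Pi_{\mathcal C}\to\Pi_{\mathcal C}^\perp$ with
$$|T|\le C,\qquad \operatorname{avg}_{B_s}|f-T\nu|^2\le s^3 .$$
Extend $T$ by zero, put $T_i=P_i^\perp TP_i$, and let $\hat\Pi_i$ be the graph of $t_iT_i$ over $\Pi_i$. Then $|\hat P_i-P_i|\le Ct_i$ and
$$|\hat P_i^\perp\Phi_i|\le t_i|W_i-T_i\Phi_i| .$$
The function $|W_i-T_i\Phi_i|$ is uniformly bounded and converges to $|f-T\nu|$ in $L^2_{loc}$ off the axis. It therefore converges in $L^2(B_{2\theta})$. Applying (2.5) on $B_{2\theta}$ gives, for large $i$,
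$$\sup_{B_\theta}|\hat P_i^\perp\Phi_i|^2\le C\operatorname{avg}_{B_{2\theta}}\big(|\hat P_i^\perp\Phi_i|^2+\theta^2\delta_i|\Phi_i|^2\big)\le C_1\theta^3t_i^2 ,$$
with $C_1$ independent of $\theta$. Choosing $(C_1+1)\theta^2\le\frac14$ gives a contradiction. ∎

*Proof of Theorem 3.1.* We may take $\tau\le\tau_0$. Define $\beta\in(0,1)$ by $\theta^\beta=\frac12$. In Steps 1 and 2, assume that $r\ge\rho/\eta$ and that
$$\sup_{B_s}|Q-Q_{\mathcal C}|\le\tau s\qquad\text{for all }s\in[r,1]. \tag{3.2}$$

*Step 1: decay of the tilt.* Let $\theta^{K+1}<r\le\theta^K$. For $k\le K$, the rescaling with radius $\theta^k$ and height $\theta^{k/2}$ has parameter at most $\eta^{3/2}$ and is $\tau_0$-close to $\mathcal C$. Start from $\Pi_0=\Pi_{\mathcal C}$, whose tilt is at most $C\sqrt\eta$. Iterating Lemma 3.2 gives planes $\Pi_0,\dots,\Pi_K$ with
$$t_k\le C2^{-k}\sqrt\eta,\qquad |P_{k+1}-P_k|\le Ct_k .$$
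Summing, the plane $\Pi=\Pi_K$ satisfies
$$|P-P_{\mathcal C}|\le C\sqrt\eta,\qquad \sup_{B_s}|P^\perp\Phi|^2\le C\eta\,s^{1+2\beta}\quad\text{for }s\in[r,1]. \tag{3.3}$$

*Step 2: the quadratic differential.* Let $q$ be the trace-free part of $Q|_\Pi$, and $q_{\mathcal C}$ that of $Q_{\mathcal C}|_{\Pi_{\mathcal C}}$, both regarded as forms on $E$. The entries of $q_{\mathcal C}$ are linear in $\operatorname{Re}w$ and $\operatorname{Im}w$, so $\Delta q_{\mathcal C}=O(\eta)$. The difference $v=q-q_{\mathcal C}$ is $O(\sqrt\eta)$ on $B_1$. For $s\in[r,1]$, (2.5), (3.2) and (3.3) give
$$\int_{B_{s/2}}e\le Cs^{n-1},\qquad \int_{B_{s/2}}e_\Pi\le C\eta\,s^{n-1+2\beta}.$$
By (2.2), Lemma 2.2 and the Cauchy–Schwarz inequality,
$$\int_{B_{s/2}}|\Delta v|\le C\sqrt\eta\,s^{n-1+\beta}.$$
The Dirichlet Green's function of $B_{1/2}$ has gradient at most $C|x-y|^{1-n}$. So if $r\le\frac18$, a sum over dyadic annuli gives
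$$\operatorname{avg}_{B_{2r}}|\nabla v|\le C\sqrt\eta+C\int_{B_{1/2}}\frac{|\Delta v(y)|}{\max(|y|,r)^{n-1}}\,dy\le C\sqrt\eta. \tag{3.4}$$
The constant is independent of $r$ because $\beta>0$.

*Step 3: conclusion.* Suppose (3.1) fails along a sequence with $\eta_i\to0$. Let $r_i\ge\rho_i/\eta_i$ be the largest radius at which equality holds in (3.1). Then (3.2) holds with $r=r_i$, and $r_i\le\eta_i/\tau\to0$.

Rescale with radius $r_i$ and height $r_i^{1/2}$. This gives a degenerating sequence on $B_2$. After passing to a subsequence, the cones converge to some $\mathcal C$, and there is a limit $\nu$ with
$$\nu(0)=0,\qquad \sup_{B_1}|\nu\otimes\nu-Q_{\mathcal C}|=\tau .$$
By (3.3), $\nu$ takes values in $\Pi_{\mathcal C}$. By (3.4), the trace-free part of $\nu\otimes\nu$ on $\Pi_{\mathcal C}$ differs from $q_{\mathcal C}$ by a constant. This constant is zero since $\nu(0)=0$. A non-negative form of rank at most one on a plane is determined by its trace-free part. Hence $\nu\otimes\nu=Q_{\mathcal C}$, a contradiction.

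This proves (3.1). The last assertion is (3.3) with $r=\rho/\eta$. ∎

**Corollary 3.3.** *There is $\kappa>0$ such that no homogeneous limit section $\nu\not\equiv0$ on $\mathbb R^n$ has degree in $(\frac12,\frac12+\kappa)$.*

*Proof.* Otherwise there are such sections $\nu_j$ with $\sup_{B_1}|\nu_j|=1$ and degrees decreasing to $\frac12$. By Proposition 2.5 they subconverge to a unit cone. Apply Theorem 3.1 to the solutions approximating $\nu_j$, for which $\rho\to0$. For large $j$ this gives $\sup_{B_r}|\nu_j|^2\ge r/2$ for all $r\le1$, contradicting the degree. ∎

## 4. Concentration Estimates

### 4.1. Pointwise Estimates

**Proposition 4.1.** *There are $\delta_0>0$ and $C$ such that every $\delta_0$-solution on $B_1$ with $|\Phi|\le1$ satisfies*
$$\sup_{B_r}|\Phi|^2\le C\big(r+|\Phi(0)|^2+\varepsilon^{2/3}\big)\qquad\text{for all }r\le1 .$$

*Proof.* Put $\Theta(r)=r^{-1}\operatorname{avg}_{B_r}|\Phi|^2$, using Lebesgue measure, so that $\Theta(1)\le1$. Let $\rho=|\Phi(0)|^2+\varepsilon^{2/3}$. By (2.5) and the monotonicity of the supremum in $r$, it suffices to bound $\Theta$ at dyadic radii $r\ge\Lambda\rho$, for one large constant $\Lambda$.

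Suppose $\Theta$ exceeds 1 at such a radius, and let $r$ be the largest one. Then $\Theta(2r)\le1<\Theta(r)\le2^{n+1}$. Rescale with radius $2r$ and height $(2r\Theta(r))^{1/2}$. The result satisfies
$$\tilde\Theta(1)\le1=\tilde\Theta(\tfrac12),\qquad |\tilde\Phi(0)|^2\le\Lambda^{-1},\qquad \tilde\varepsilon\le\Lambda^{-3/2}.$$

Consider a sequence of such rescalings with $\Lambda\to\infty$ and $\delta_0\to0$. It is degenerating by (2.5). Any limit $\nu$ satisfies the same two conditions on $\tilde\Theta$, and $\nu(0)=0$. By Proposition 2.5, $h(0,s)/s$ is non-decreasing, and these conditions force it to be constant. So $\nu$ is a cone, whose amplitude $b_n$ depends only on $n$.

Consequently, for $\Lambda$ large and $\delta_0$ small, the rescaling of $\Phi$ with radius $r$ and height $(b_n\Theta(r)r)^{1/2}$ satisfies the hypothesis of Theorem 3.1 with $\tau=1$. Its value of $\rho$ is at most $C\rho/r$. The theorem gives $\sup_{B_s}|\Phi|^2\le Cs$ for $C\rho/\eta\le s\le r$. Taking $\Lambda\ge C/\eta$ completes the proof. ∎

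The next proposition is a non-linear counterpart of the concentration principle of [P1]. It requires no control of the connection.

**Proposition 4.2.** *There is $\tau_1>0$ with the following property. Let $\Phi$ be a $\tau_1$-solution on $B_1$ with $\varepsilon\le\tau_1$, and suppose $|Q-a\otimes a|\le\tau_1$ for a unit vector $a$. Then*
$$\sup_{B_{3/4}}|\omega|+\|\nabla\sigma\|_{L^2(B_{1/2})}\le Ce^{-c/\varepsilon},\qquad |Q(y)-Q(0)|\le C(|y|+\varepsilon)\ \text{ on }B_{1/4}.$$

*Proof.* Consider the symmetric product $(a\otimes v)\wedge(b\otimes v')=(a\wedge b)\otimes(v\wedge v')$ on $E\otimes V$. Then $\omega=\frac12\Phi\wedge\Phi$, and
$$\nabla\omega=\Phi\wedge X,\qquad \Delta\omega=\sum_jX_j\wedge X_j+\varepsilon^{-2}\Phi\wedge\mathcal N(\Phi)+\Phi\wedge\mathcal R\Phi .$$
The last term is the induced action of $\mathcal R$ on $\omega$. If $s_i$ are the singular values of $\Phi$, then
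$$\langle\Phi\wedge\mathcal N(\Phi),\omega\rangle=\sum_{i<j}s_i^2s_j^2\,(2|\Phi|^2-s_i^2-s_j^2)\ge|\Phi|^2|\omega|^2 .$$

Let $X''$ be the component of $X$ in $\nu^\perp\otimes\sigma^\perp$. The $\sigma^\perp$-component of the Dirac equation gives $|X'|\le C|X''|$, as in Lemma 2.2. Also $|(\nu\otimes\sigma)\wedge X|=|\nu||X''|$. Therefore
$$|X'|\le C\big(|\nabla\omega|+|\omega||X|\big). \tag{4.1}$$
Since $X_j-X_j'$ has rank at most one, $|X_j\wedge X_j|\le C|X||X'|$. These inequalities and $|\Phi|^2\ge\frac12$ yield
$$\Delta|\omega|^2\ge|\nabla\omega|^2+\big(\varepsilon^{-2}-C-C_1|X|^2\big)|\omega|^2. \tag{4.2}$$

The term $C_1|X|^2$ is removed by a weight. Let $u=u_{\mathbb Ra}$. By Lemma 2.2 and (2.4),
$$u\le C\tau_1,\qquad\Delta u\ge c|X|^2-C,\qquad|\nabla u|^2\le C\tau_1(|X|^2+1).$$
For $G=e^{Mu}|\omega|^2$, the cross term is bounded using $4M|\nabla u||\omega||\nabla\omega|\le|\nabla\omega|^2+4M^2|\nabla u|^2|\omega|^2$. This gives
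$$\Delta G\ge\Big(\varepsilon^{-2}-C_M+\big(cM-C_1-CM^2\tau_1\big)|X|^2\Big)G .$$
Choose $M$ large and then $\tau_1$ small, so that $\Delta G\ge\frac12\varepsilon^{-2}G$. For $y\in B_{3/4}$, comparison with $\cosh(c\operatorname{dist}(\cdot,y)/\varepsilon)$ on $B_{1/5}(y)$ gives the bound on $\omega$.

Integrating (4.2) against a cut-off function, and using (2.5) to bound $X$ in $L^2$, gives $\|\nabla\omega\|_{L^2(B_{1/2})}\le Ce^{-c/\varepsilon}$. The bound on $\nabla\sigma$ follows from (2.6) and (4.1).

Finally, let $D=\gamma\circ\nabla$ act on sections of $E$. By (2.6), $\|D\nu\|_{L^2(B_{1/2})}\le Ce^{-c/\varepsilon}$. The operator $D^*D=\nabla^*\nabla+O(\delta)$ is coercive with Dirichlet conditions. Let $\hat\nu$ solve $D^*D\hat\nu=0$ on $B_{1/2}$ with the boundary values of $\nu$. Then
$$\|\nu-\hat\nu\|_{L^2}\le Ce^{-c/\varepsilon},\qquad\|\hat\nu\|_{C^1(B_{3/8})}\le C .$$
For $y\in B_{1/4}$, the mean of $|Q-\hat\nu(y)\otimes\hat\nu(y)|$ over $B_{\varepsilon^2}(y)$ is thus at most $C\varepsilon^2$. Lemma 2.3 on this ball gives $|Q(y)-\hat\nu(y)\otimes\hat\nu(y)|\le C\varepsilon$, and the last estimate follows. ∎

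**Theorem 4.3.** *Every $\delta_0$-solution on $B_1$ with $|\Phi|\le1$ satisfies, on $B_{1/2}$,*
$$|\omega|\le C\varepsilon^{2/3}e^{-c|\Phi|^3/\varepsilon},\qquad |Q(x)-Q(y)|\le C\big(|x-y|+\varepsilon^{2/3}\big).$$

*Proof.* Fix $x\in B_{1/2}$ and let $s=|\Phi(x)|^2$. Proposition 4.1, applied about $x$, gives
$$|\Phi(y)|^2\le C\big(s+|y-x|+\varepsilon^{2/3}\big). \tag{4.3}$$
Let $\Lambda$ be a large constant. If $s\le\Lambda\varepsilon^{2/3}$, both estimates follow from (4.3) and $|\omega|\le|\Phi|^2$.

Otherwise, rescale about $x$ with radius $s/\Lambda$ and height $s^{1/2}$. The new parameter is $\Lambda\varepsilon s^{-3/2}\le\Lambda^{-1/2}$. By (4.3), the rescaling is bounded on $B_{\Lambda/4}$ independently of $\Lambda$. As $\Lambda\to\infty$, every limit is a bounded limit section on $\mathbb R^n$ with $|\nu(0)|=1$, and so is constant. Hence Proposition 4.2 applies for a fixed large $\Lambda$. It gives
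$$|\omega(x)|\le Cs\,e^{-cs^{3/2}/\varepsilon}\le C\varepsilon^{2/3}e^{-cs^{3/2}/2\varepsilon}.$$
For $|y-x|\le s/(5\Lambda)$ it also gives
$$|Q(y)-Q(x)|\le C\big(|y-x|+\varepsilon s^{-1/2}\big)\le C\big(|y-x|+\varepsilon^{2/3}\big).$$
For larger $|y-x|$, use (4.3). ∎

### 4.2. Integral Estimates

Fix $p\in(1,\infty)$ and put
$$I(\Phi)=\varepsilon^{-2(p+2)/3}\int_{B_{1/2}}|\omega|^p .$$

**Theorem 4.4.** *There are $\delta_p>0$ and $C_p$ such that $I(\Phi)\le C_p$ for every $\delta_p$-solution on $B_1$ with $|\Phi|\le1$.*

We first treat solutions near a cone.

**Lemma 4.5.** *There is $\eta_1>0$ such that every $\eta_1$-solution with $\sup_{B_1}|Q-Q_{\mathcal C}|\le\eta_1$ for a unit cone satisfies*
$$\int_{B_{1/4}}|\omega|^p\le C_p\,\varepsilon^{2(p+2)/3}.$$

*Proof.* Let $\Sigma_s=\{|\Phi|^2\le s\}\cap B_{1/4}$, with $\varepsilon^{2/3}\le s\le\eta_1$. A point $x\in\Sigma_s$ lies within $C\eta_1$ of the axis. So for small $\eta_1$, Theorem 3.1 applies about $x$ with a fixed small $\tau$ and with $\rho\le Cs$.

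If $y\in\Sigma_s$ has the same $z$-coordinate as $x$ and $|y-x|\ge Cs$, then (3.1) gives $s\ge|\Phi(y)|^2\ge\frac12|y-x|$. Thus every slice of $\Sigma_s$ normal to the axis has diameter at most $Cs$, and $\operatorname{Vol}(\Sigma_s)\le Cs^2$. This bound is trivial for $s\ge\eta_1$. Now sum the first estimate of Theorem 4.3 over the levels $s=2^k\varepsilon^{2/3}$. ∎

*Proof of Theorem 4.4.* The argument is an iteration over coverings, as in [HHL]. Let $S(\varepsilon_0,\delta)<\infty$ be the supremum of $I$ over $\delta$-solutions with $|\Phi|\le1$ and parameter at least $\varepsilon_0$.

Suppose $|\Phi|^2\le\Theta r\le1$ on a ball $B_r(x)\subset B_1$. Rescaling with height $(\Theta r)^{1/2}$ increases the parameter. So $B_{r/2}(x)$ contributes at most
$$r^{n-2}\,\Theta^{2(p-1)/3}\,S(\varepsilon_0,\delta) \tag{4.4}$$
to $I(\Phi)$.

If the theorem fails, there are numbers $S_i=S(\varepsilon_{0,i},1/i)\to\infty$ and solutions in the corresponding classes with $I(\Phi_i)\ge S_i/2$. This sequence is degenerating; let $\nu$ be a limit. If $\nu\equiv0$, apply (4.4) to a fixed finite cover, on which $\Theta\to0$. This gives $I(\Phi_i)=o(S_i)$, a contradiction.

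So $\nu\not\equiv0$. Let $Z'$ be the set of zeros in $\overline B_{1/2}$ with $N(x,0^+)\ge\frac12+\kappa$. It is compact, and Proposition 2.5 gives
$$\sup_{B_r(x)}|\nu|^2\le Cr^{1+2\kappa}\qquad\text{for }x\in Z',\ r\le\tfrac14 .$$
Since $\dim Z'\le n-2$ and $p>1$, we can cover $Z'$ by finitely many balls $B_{r_j/4}(x_j)$, with $x_j\in Z'$, for which $\sum_jr_j^{\,n-2+4\kappa(p-1)/3}$ is as small as desired. By (4.4), these balls contribute at most $S_i/4$ for large $i$.

By Corollary 3.3, at every remaining point of $\overline B_{1/2}$ either $\nu\ne0$, or some rescaling of $\nu$ is $\eta_1/2$-close to a unit cone. Theorem 4.3 and Lemma 4.5 bound the contribution of a neighborhood of such a point, uniformly for large $i$. By compactness, $S_i/2\le C+S_i/4$, a contradiction. ∎

## 5. Generalized Seiberg–Witten Equations

This section shows that the six cases are rank-one Dirac systems. See [P1, Section 4] and [WZ] for the Seiberg–Witten data.

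**Proposition 5.1.** *In each of Cases (I)–(VI), after multiplying $\varepsilon$ by a fixed constant, $(\Phi,A)$ solves (2.1), and $|\mathsf F_A|=c\,\varepsilon^{-2}|\omega|$ for a constant $c>0$.*

*Proof.* **Cases (I)–(V).** The spinor bundle has the form $E\otimes_{\mathbb R}V$, where $E$ has fiber $\mathbb H$.

In Cases (I) and (III), $E$ is the real form of the tensor product of the (positive) spin bundle with the auxiliary $SU(2)$-bundle, and $V$ is a Hermitian line bundle. If $Y$ is not spin, $E$ and $V$ exist only locally, up to a common sign. This suffices because the estimates are local.

In Cases (II), (IV) and (V), $V$ is the adjoint bundle, and $E$ is $\Lambda^0\oplus\Lambda^1$, $\Lambda^1$ and $\Lambda^0\oplus\Lambda^2_+$ respectively. In all five cases $\gamma$ is Clifford multiplication, and the first equation of (2.1) is the Dirac equation.

The Lie algebra of the gauge group is identified conformally with $\mathfrak{so}(V)=\Lambda^2V$. The unit quaternions $I,J,K$ span $\Lambda^2_+E$. Hence $\mu(\Phi,\Phi)$ is a constant multiple of $\omega^+\in\Lambda^2_+E\otimes\Lambda^2V$. In a singular value decomposition $\Phi=\sum s_i\,a_i\otimes v_i$, we have
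$$\omega=\sum_{i<j}s_is_j\,(a_i\wedge a_j)\otimes(v_i\wedge v_j).$$
The $v_i\wedge v_j$ are orthonormal and the $a_i\wedge a_j$ are decomposable, so $|\omega^+|^2=\frac12|\omega|^2$. Thus $|\mu|^2$ is a constant multiple of $|\omega|^2$.

In the Weitzenböck formula, $A$ contributes the Clifford action of $\mathsf F_A$ on $\Phi$. By the curvature equation, this is a positive multiple of $\varepsilon^{-2}\operatorname{grad}|\mu|^2$, and hence of $\varepsilon^{-2}\mathcal N(\Phi)$. The remaining curvature terms act only on $E$, and they define $\mathcal R$.

**Case (VI).** Take $E=T^*Y$ and $V=u^*T\mathbb H^k$, and let $\gamma$ be the symbol of $d+d^*$. The equations are
$$d_A\Psi=0,\qquad d_A^*\Psi=0,\qquad F_A(\xi,\xi')=-\Psi(\xi)\wedge\Psi(\xi').$$
The Bochner formula for harmonic maps is the second equation of (2.1), with $\mathcal R=\operatorname{Ric}$. ∎

From now on $\varepsilon$ is normalized as in this proposition.

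*Proof of Theorems 1.1 and 1.2.* By (2.5), $\sup_Y|\Phi|\le C$. Cover $Y$ by finitely many small balls. Theorem 4.3 gives (1.2) and (1.3), and Theorem 4.4 gives the $L^p$ bounds. In dimension 4, the Chern–Weil formula shows that $\|F_A\|_{L^2}^2-2\|F_A^+\|_{L^2}^2$ depends only on the bundle. This gives the bound on the Yang–Mills energy.

For (1.4), fix $x$ and let $m^2=|\Phi(x)|^2+\varepsilon^{2/3}$. By (1.3), $|\Phi|^2+\varepsilon^{2/3}$ is comparable to $m^2$ on the ball of radius $c\,m^2$ about $x$, for small $c$. By (1.2), $|F_A|\le Cm^{-4}$ there. The rescaling with this radius and height $m$ therefore has bounded spinor and bounded curvature. In Uhlenbeck's gauge [U] on a smaller ball, the connection is bounded in $L^{1,p}$ for every $p<\infty$. The Dirac equation then bounds the spinor in $C^1$. Scaling back gives $|\nabla_A\Phi(x)|\le C/m$. ∎

## 6. Limiting Profiles

This section concerns Cases (I), (II) and (VI), in which the full curvature is a quadratic function of the spinor.

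### 6.1. The Fiducial Solution

For $b>0$ there is a smooth radial function $H_b>b|w|/2$ on $\mathbb C$ with
$$\Delta\log H_b=H_b-\frac{b^2|w|^2}{4H_b}=:2J_b, \tag{6.1}$$
such that $\log(2H_b/b|w|)$ and its derivative decay exponentially. This is the Painlevé III solution of [MSWW, Section 3], with $H_b=\frac b2|w|e^{2h_t}$ and $b=16t^2$ in their notation. Integrating (6.1) gives $\int_{\mathbb C}J_b=\pi$.

Let $V_0$ be the trivial plane bundle with orthonormal frame $v_1,v_2$, and put $\zeta=(v_1+iv_2)/\sqrt2$. Give $V_0$ the metric connection for which $H_b^{1/2}\zeta$ is holomorphic. The **fiducial solution** of the cone (1.5) is the pull-back to $\mathbb R^n$ of this connection and of $\Psi=a_1\otimes\Psi_1+a_2\otimes\Psi_2$, where
$$\Psi_1+i\Psi_2=H_b^{1/2}\,\zeta+\frac{bw}{2H_b^{1/2}}\,\bar\zeta. \tag{6.2}$$
The bundle $V$ is the sum of $V_0$ and a flat bundle. Solutions are identified under isometries of $V$. In Case (I) the two orientations of $V_0$ give two conjugate fiducial solutions. By scaling, $\max J_b=b^{2/3}\max J_1$.

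### 6.2. Entire Solutions

*Proof of Theorem 1.3.* Here $\varepsilon=1$. Put $M(R)=\sup_{B_R}|\Psi|^2$.

*Step 1: bounded solutions.* If $\Psi$ is bounded, the solutions $\Psi(R\,\cdot)$ degenerate, along some $R_i\to\infty$, to a bounded and hence constant limit section. Let $\Pi$ be a line containing its value. Then $\sup_{B_{R_i}}|P^\perp\Psi|\to0$, so $P^\perp\Psi=0$. By Lemma 2.2, $e=0$. Thus $\Psi$ is parallel and $F_A=0$.

*Step 2: reduction to a plane.* Suppose $M(R)\to\infty$. Choose $R_i\to\infty$ such that $b_i=M(R_i)/R_i$ satisfies $M(R)\le2b_iR$ for all $R\ge R_i$. The rescalings with radius $R_i$ and height $M(R_i)^{1/2}$ subconverge to a limit section with
$$\nu(0)=0,\qquad\sup_{B_1}|\nu|=1,\qquad|\nu|^2\le2\max(1,|y|).$$
This is a unit cone $\mathcal C$, so Theorem 3.1 applies for large $i$. In the original coordinates its conclusions hold down to the radius
$$r_i=\eta^{-1}\big(|\Psi(0)|^2b_i^{-1}+b_i^{-1/3}\big).$$
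For small $\tau$ they give $M(r_i)\le2b_ir_i$. If $b_i\to0$, then $r_i\to\infty$ while $M(r_i)$ stays bounded, which is impossible. So we may assume $b_i\to b\in(0,\infty)$, and then $r_i$ is bounded.

For every fixed large $R$, the planes $\Pi_i$ of Theorem 3.1 satisfy
$$\sup_{B_R}|P_i^\perp\Psi|^2\le b_iR^{1+2\beta}R_i^{-2\beta}\longrightarrow0 .$$
Hence $\Psi$ takes values in a fixed plane, which must be $\Pi_{\mathcal C}$. Since $\tau$ is arbitrary, (3.1) also gives
$$Q=b\,Q_{\mathcal C}+o(|y|)\qquad\text{as }|y|\to\infty. \tag{6.3}$$

*Step 3: reduction to two dimensions.* Write $\Psi=a_1\otimes\Psi_1+a_2\otimes\Psi_2$ and $w=y_1+iy_2$. The Dirac equation for the cone says
$$\gamma_1a_1=-\gamma_2a_2,\qquad \gamma_1a_2=\gamma_2a_1 .$$
The vectors $\gamma_1a_1$, $\gamma_1a_2$, $\gamma_ja_1$, $\gamma_ja_2$ with $j\ge3$ are linearly independent. For $n=3$ these relations show that they are orthonormal. In Case (VI) the relations force $\Pi_{\mathcal C}=\operatorname{span}(dy_1,dy_2)$, and independence is clear. The Dirac equation for $\Psi$ therefore splits as
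$$\nabla_z\Psi=0,\qquad (\nabla_1+i\nabla_2)\phi=0,\qquad\text{where }\phi=\Psi_1+i\Psi_2 .$$

The curvature is a constant multiple of $(\Psi_1\wedge\Psi_2)\,dy_1\wedge dy_2$. In Case (VI) this is immediate, and in Cases (I) and (II) it holds because $a_2=\pm\gamma_3a_1$. So the solution is pulled back from $\mathbb C$.

Use the convention $(v\wedge v')x=\langle v',x\rangle v-\langle v,x\rangle v'$. Then $(\Psi_1\wedge\Psi_2)\phi=i\mathcal N(\phi)$, and holomorphicity gives $F_{12}\phi=i\Delta\phi$. Comparing with (2.1) fixes the constant: $F_{12}=\Psi_1\wedge\Psi_2$. The complex bilinear square $(\phi,\phi)$ is holomorphic. By (6.3), it equals $bw$ after a translation.

*Step 4: uniqueness in the plane.* Put $J=|\Psi_1\wedge\Psi_2|$ and $H=\frac12|\phi|^2+J$. Since $|\phi|^4=b^2|w|^2+4J^2$, wherever $H>0$ we have
$$2J=H-\frac{b^2|w|^2}{4H}. \tag{6.4}$$
Where $J>0$, the sections $\Psi_1,\Psi_2$ span and orient a plane bundle $V_0$. The component of $\phi$ along $\zeta$ has squared norm $H$, and it is holomorphic for the projected connection. The Gauss equation gives the curvature of that connection, and hence
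$$\Delta\log H=2J+\frac2J\Big(|(\nabla_1\Psi_1)^\perp|^2+|(\nabla_1\Psi_2)^\perp|^2\Big), \tag{6.5}$$
where $\perp$ is the projection to $V_0^\perp$.

By (6.3), $H/H_b\to1$ at infinity. At a maximum where $H>H_b$, (6.4) would give $J>J_b>0$. Then $\Delta\log(H/H_b)>0$ by (6.1) and (6.5), which is impossible. So $H\le H_b$ and $J\le J_b$.

For the reverse inequality, consider large annuli $R\le|w|\le2R$. By (6.3), the singular vector $\sigma$ changes sign around them. By Proposition 4.2, the scale-invariant integral $\int|\nabla\sigma|^2$ over them tends to zero. So there are arbitrarily large circles whose holonomy turns a unit vector through an angle $\pi-o(1)$. This angle is at most the integral over the enclosed disk of the operator norm of $F_{12}$, which is $J$. Hence
$$\int_{\mathbb C}J\ge\pi=\int_{\mathbb C}J_b .$$

It follows that $J=J_b>0$ and $H=H_b$ everywhere. By (6.5) and the holomorphicity of $\phi$, the bundle $V_0$ is parallel, and its complement is flat. Choose the frame of $V_0$ in which the $\zeta$-component of $\phi$ is positive. This gives (6.2). ∎

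### 6.3. Profiles Along the Singular Set

*Proof of Theorem 1.4.* By Theorem 4.3, $Q_i\to Q_0=\Phi_0\otimes\Phi_0$ uniformly, and $Q_0$ is Lipschitz.

(1) Let $x\in\mathcal Z$. By a diagonal argument, every subsequential limit of $r^{-1}Q_0(\exp_x(ry))$ as $r\to0$ comes from a limit section with $|\nu|^2\le C|y|$. Such a section is zero or a cone. If all of them are zero, set $\nu_x=0$.

Otherwise, let $\nu_x$ be a cone that occurs, with amplitude $b$. Given $\tau$, there is a small radius $r$ at which Theorem 3.1 applies to $\Phi_i$ for all large $i$, with height $(br)^{1/2}$. Letting $i\to\infty$ gives
$$\sup_{B_s(x)}|Q_0-\nu_x\otimes\nu_x|\le\tau bs\qquad\text{for all }s\le r .$$
This proves (1).

(2) The rescalings $\Psi_i$ have parameter 1, and $|\Psi_i|^2\le C(1+|y|)$ by (1.3). Their curvatures are therefore locally bounded. By [U] and elliptic regularity, they subconverge smoothly modulo gauge to an entire solution $\Psi$, to which Theorem 1.3 applies.

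Suppose $b=b(x)>0$. For large $i$, Theorem 3.1 applies at the same radius $r$ about $x_i$. It shows that $Q(\Psi)$ is within $\tau bR$ of $\nu_x\otimes\nu_x$ on $B_R$, for all large $R$. Since $\tau$ is arbitrary, $\Psi$ is a translate of a fiducial solution of $\nu_x$.

Suppose $b(x)=0$. Given $\lambda\in(0,1)$, there is a small $r$ with $|\Phi_i|^2\le\lambda r$ on $B_r(x_i)$ for large $i$. Apply Proposition 4.1 to the rescaling with radius $r$ and height $(\lambda r)^{1/2}$. This gives $|\Psi|^2\le C(\lambda|y|+1)$, with $C$ independent of $\lambda$. So $\Psi$ is bounded, and hence flat and parallel.

(3) Let $b(x)>0$, and take a small disk through $x$ normal to the axis of $\nu_x$. For large $i$, the top eigenline of $Q_i$ along its boundary is close to the loop
$$\vartheta\longmapsto\big[\cos(\vartheta/2)\,a_1+\sin(\vartheta/2)\,a_2\big].$$
This loop is not contractible in the projective space $\mathbb P(E_x)$. So the top eigenvalue of $Q_i$ is multiple at some point of the disk. At that point $|\omega_i|\ge c|\Phi_i|^2$, and Theorem 4.3 gives $|\Phi_i|^2\le C\varepsilon_i^{2/3}$. Shrinking the disk produces the points $x_i$. By (2),
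$$\liminf_{i\to\infty}\varepsilon_i^{4/3}\|F_{A_i}\|_{C^0}\ge c_*b(x)^{2/3}.$$

Conversely, let $x_i$ be a maximum point of $|F_{A_i}|$. Along a subsequence on which $|\Phi_i(x_i)|\varepsilon_i^{-1/3}\to\infty$, (1.2) gives $\varepsilon_i^{4/3}|F_{A_i}(x_i)|\to0$. Along one on which this ratio is bounded and $x_i\to x$, (2) bounds the limit superior by $c_*b(x)^{2/3}$. ∎

## Appendix A. The Frequency Function

*Proof of Proposition 2.5.* Let $D=\gamma\circ\nabla$, so that $D^*D=-\Delta$. Put $\nu_s=\chi(|\nu|/s)\nu$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. This section is smooth and vanishes near the zero set. As $s\to0$, we have $\nabla\nu_s\to\nabla\nu$ and $D\nu_s\to0$ in $L^2_{loc}$.

Let $\varphi$ be a compactly supported function and $\xi$ a compactly supported vector field. Integration by parts gives
$$\int\varphi|\nabla\nu_s|^2+\tfrac12\nabla\varphi\cdot\nabla|\nu_s|^2=\int\langle D\nu_s,D(\varphi\nu_s)\rangle,$$
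$$\int|\nabla\nu_s|^2\operatorname{div}\xi-2\langle\partial_j\nu_s,\partial_k\nu_s\rangle\partial_j\xi_k=\int|D\nu_s|^2\operatorname{div}\xi-2\langle D\nu_s,\gamma_j\partial_k\nu_s\rangle\partial_j\xi_k .$$
The right sides tend to zero; compare [LPZ, Section 2]. Put $\mathcal D(r)=\int_{B_r}|\nabla\nu|^2$. Radial choices of $\varphi$ and $\xi$ then give, for almost every $r$,
$$\mathcal D(r)=\int_{\partial B_r}\langle\nu,\partial_r\nu\rangle,\qquad r\mathcal D'(r)=(n-2)\mathcal D(r)+2r\int_{\partial B_r}|\partial_r\nu|^2 .$$
Statement (1) follows from these identities by Almgren's computation [DS, Section 3.4].

By Proposition 2.4, $\nu$ has non-zero homogeneous **tangents** at each point $x$, of degree $N(x,0^+)$. They are limit sections on $\mathbb R^n$, and their degree is positive if $\nu(x)=0$. If $\nu$ is homogeneous of degree $\alpha$, the usual consequences of monotonicity hold:

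- $N(y,0^+)\le\alpha$ for all $y$;
- equality holds exactly on the subspace $L$ along which $\nu$ is invariant;
- a tangent at $y$ is invariant along $L+\mathbb Ry$.

If $\alpha>0$, then $L$ has codimension at least 2. Indeed, a section depending on one variable satisfies $\gamma_1\partial_1\nu=0$ and so is constant. Federer's dimension reduction [DS, Section 3.6] now gives (3).

For (2), it suffices to show that a non-zero homogeneous limit section of degree $\alpha\in(0,\frac12]$ is a cone. We use downward induction on $\dim L$. A tangent at a zero outside $L$ would have degree in $(0,\frac12)$ and a larger invariant subspace, contrary to the inductive hypothesis. So $\nu$ is a nowhere vanishing two-valued harmonic map on $L^\perp-\{0\}$.

If $\nu$ were single-valued, it would extend harmonically across the origin and have integer degree. Hence $\dim L^\perp=2$, the monodromy is $-1$, and $\alpha=\frac12$. Thus $\nu=\operatorname{Re}(w^{1/2})c_1+\operatorname{Im}(w^{1/2})c_2$ for some $c_1,c_2\in E$. The Dirac equation gives $\gamma_1c_1=-\gamma_2c_2$ and $\gamma_1c_2=\gamma_2c_1$. Therefore $|c_1|=|c_2|$ and
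$$\langle c_1,c_2\rangle=\langle\gamma_1c_1,\gamma_2c_1\rangle=0 .$$
So $\nu$ is a cone. ∎

## Appendix B. Harmonic Sections of the Möbius Bundle

The **Möbius bundle** is the flat real line bundle on $\mathbb R^n-\{w=0\}$ with monodromy $-1$.

**Lemma B.1.** *Let $f$ be a vector-valued harmonic section of the Möbius bundle over $B_1-\{w=0\}$, with $|f|\le1$. There are constant vectors $c_1,c_2$, of norm at most $C$, such that*
$$\operatorname{avg}_{B_r}\big|f-c_1\operatorname{Re}w^{1/2}-c_2\operatorname{Im}w^{1/2}\big|^2\le r^3\qquad\text{for }r\le1 .$$

*Proof.* Write $w=se^{i\vartheta}$ and expand
$$f=\sum_{k\in\frac12+\mathbb Z}s^{|k|}g_k(s,z)\,e^{ik\vartheta}.$$
Regard $s$ as the radial coordinate of $\mathbb R^{d}$, where $d=2|k|+2$ is an integer. Then $g_k$ is harmonic on the unit ball of $\mathbb R^d\times\mathbb R^{n-2}$ away from $\{s=0\}$. It satisfies $|g_k|\le s^{-|k|}=o(s^{2-d})$, so the singularity is removable.

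Expand each $g_k$ in homogeneous harmonic polynomials. This writes $f$ as a sum of homogeneous sections of degrees $\frac12,\frac32,\dots$, which are orthogonal in $L^2(B_r)$ for every $r$. The terms of degree $\frac12$ are combinations of $\operatorname{Re}w^{1/2}$ and $\operatorname{Im}w^{1/2}$, and both estimates follow. ∎
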